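# Superheating and Hysteresis of Type II Superconductors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stable solutions of the Ginzburg–Landau system for a superconducting cylinder in a parallel field $h$ of the order of the thermodynamic critical field, when the Ginzburg–Landau parameter $\kappa$ is large. Solutions may have any number of vortices. We prove that every stable solution satisfies $|\psi|^2\ge 2/3-o(1)$ on the boundary. It follows that in a star-shaped sample the mean square induction is at least $h^2-5/18-o(1)$. Thus above the superheating field $H_{\rm S}=\sqrt{5/18}$ no stable state of any kind keeps the field out. We then construct local minimizers with a number of vortices of order $\kappa$, confined by a nonlinear Meissner layer, which show that this bound is sharp for every $h$. Together these results determine the hysteresis loop of a large sample: a stable superconducting state with bulk induction $b\ge0$ exists if and only if $b\le h\le (b^2+H_{\rm S}^2)^{1/2}$.

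**Keywords.** Ginzburg–Landau system, superheating field, surface barrier, hysteresis, stable solutions, obstacle problem.

## 1. Introduction

### 1.1. Problems and motivations

#### 1.1.1. Stable states of a superconducting cylinder

Consider a long superconducting cylinder in a constant magnetic field $h\ge 0$ parallel to its axis. Its cross section $\Omega\subset\mathbb R^2$ is always assumed bounded, smooth and simply connected. In the units of Pan [P], its states are the critical points of
$$
\mathcal G[\psi,A]=\int_\Omega\big\{|D\psi|^2+V+(H-h)^2\big\}dx,\qquad D=\frac\lambda\kappa\nabla-iA,\quad H=\lambda\,\mathrm{curl}\,A,\quad V=\tfrac12(1-|\psi|^2)^2 .
$$
Here $\lambda\in(0,1]$ is the penetration length, and the thermodynamic critical field is $H_C=1/\sqrt2$. The Euler–Lagrange system is
$$
\begin{cases}-D^2\psi=(1-|\psi|^2)\psi,\quad \lambda\nabla^\perp H=J&\text{in }\Omega,\\ \nu\cdot D\psi=0,\quad H=h&\text{on }\partial\Omega,\end{cases}\tag{1.1}
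$$
where $J=-\mathrm{Im}(\bar\psi D\psi)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. A solution is called *stable* if the second variation of $\mathcal G$ is nonnegative there. We write $\rho=f^2=|\psi|^2$ and $e=|D\psi|^2+V$, and $\langle\cdot\rangle_S$ denotes the mean over $S$.

#### 1.1.2. The superheating field

Galaiko [Ga], Kramer [Kr] and Chapman [C] found that for large $\kappa$ the Meissner state of a half-space loses stability at
$$
H_{\rm S}=\sqrt{5/18}=\tfrac{\sqrt5}{3}H_C .
$$
Rigorous results were obtained by Berestycki, Bonnet and Chapman [BBC], Bonnet, Chapman and Monneau [BCM] and Pan and Kwek [PK] in two dimensions, and by Bates and Pan [BaP] and Pan [P] in three dimensions. See also Román [Ro] for recent work. These papers treat solutions without zeros. The value $H_{\rm S}$ appears in them as the field at which a branch reaches the edge of a set where the energy is convex. This does not exclude other stable solutions, with vortices or a depleted layer near the boundary, which screen a stronger field.

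**Question 1.1.** Is $H_{\rm S}$ the largest field that *any* stable solution can keep out of a large sample? If $h>H_{\rm S}$, how much of the field must enter?

#### 1.1.3. Hysteresis

The surface barrier of Bean and Livingston [BL] persists after vortices have entered. Using the London model, Ternovskii and Shekhata [TS] and Clem [Cl] predicted that a vortex lattice of induction $b$ is separated from the surface by a vortex-free layer. They also predicted that it survives while $h$ ranges from about $b$ to $(b^2+H_s^2)^{1/2}$, where $H_s$ depends on a cutoff at the scale of the core. Vodolazov, Maksimov and Brandt [VMB] found, by numerical and formal analysis of the Ginzburg–Landau equations, that vortices enter when the superfluid velocity at the surface reaches a threshold.

Local minimizers with a prescribed number of vortices were constructed by Serfaty [S], Sandier and Serfaty [SS1, Chapter 11], Contreras and Serfaty [CS], and Contreras and Jerrard [CJ]. In their units the applied field is $h_{ex}=\kappa h$. The result of [CJ] reaches $h_{ex}\le c\kappa^{1/4}$, and extending it towards the superheating field is stated there as an open problem. Rodiac [R] derived stability conditions for limiting vorticities. We consider $h$ of order one, both below and above $H_{\rm S}$.

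**Definition 1.2.** The *hysteresis region* $\mathcal L$ is the set of pairs $(h,b)\in[0,\infty)^2$ for which there are $\kappa_n\to\infty$, $\lambda_n\to0$ and stable solutions of (1.1) with applied field $h$, such that $|\psi_n|\to1$ and $H_n\to b$ in $L^2(\Omega)$.

**Question 1.3.** What is $\mathcal L$?

### 1.2. Mathematical challenges

#### 1.2.1. Lack of control on the vortices

At these fields the vortices of an arbitrary solution may be as dense as their cores, so the usual vortex ball estimates give no information. The stable entire solutions of the rescaled equation were classified by Liu and Zhao [LZ] under the condition $|u|\to1$ at infinity. That condition fails when there is a current. We work on the boundary instead, where the normal derivative of a blow-up limit is a Jacobi field with zero trace. Translations were used as variations in a related way by Jimbo and Sternberg [JS], and our logarithmic cutoff is that of [BCN].

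#### 1.2.2. The barrier is microscopic

When $b<h$, one more vortex lowers the energy by an amount of order $\kappa^{-1}$, whereas the barrier against its entry is of order $\kappa^{-2}$. Local minimality therefore cannot be read off from a limiting energy. Moreover, the screening current is comparable with the depairing current, so $|\psi|$ is not close to $1$ in the boundary layer. As in [S, CS, CJ], we minimize under constraints and show that they are inactive. Here this requires pointwise estimates, at the scale of one core, in a nonlinear medium containing of order $\kappa$ vortices.

### 1.3. Outlines

Section 2 recalls the known facts that we use.

Section 3 treats arbitrary stable solutions. Theorem 3.2 shows that $|\psi|^2\ge2/3-o(1)$ and $|J|^2\le4/27+o(1)$ uniformly on $\partial\Omega$. Theorem 3.3 converts this into bounds for $\langle H^2\rangle_\Omega$.

In Section 4 we solve the limiting problem, which is a quasilinear obstacle problem. In Section 5 we construct local minimizers near its solution whenever $0<b<h<(b^2+H_{\rm S}^2)^{1/2}$; see Theorem 5.1.

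Section 6 contains the main results. Theorem 6.1 answers Question 1.3:
$$
\mathcal L=\big\{(h,b):\ 0\le b\le h\le\sqrt{b^2+5/18}\,\big\}.
$$
Theorem 6.2 answers Question 1.1 for star-shaped $\Omega$. The infimum of $\langle H^2\rangle_\Omega$ over *all* stable solutions tends to $(h^2-5/18)_+$ as $\kappa\to\infty$ and then $\lambda\to0$.

## 2. Preliminaries

### 2.1. Basic properties of solutions

In the Coulomb gauge, solutions of (1.1) are smooth on $\overline\Omega$ and satisfy $|\psi|\le1$; see [SS1, Chapter 3]. Multiplying the first equation by $\bar\psi$ gives
$$
\int_\Omega|D\psi|^2=\int_\Omega\rho(1-\rho).\tag{2.1}
$$
For a stable solution, variations of $\psi$ alone give
$$
\int_\Omega\big\{|D\phi|^2-(1-\rho)|\phi|^2+2(\mathrm{Re}\,\bar\psi\phi)^2\big\}\ge0\qquad\text{for all }\phi\in C^\infty(\overline\Omega,\mathbb C).\tag{2.2}
$$
By (1.1), the stress tensor $\mathbf T_{kl}=2\,\mathrm{Re}(D_k\psi\overline{D_l\psi})+(H^2-e)\delta_{kl}$ is divergence free, and $\mathbf T\nu=(h^2-e)\nu$ on $\partial\Omega$. Hence
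$$
\int_\Omega\mathbf T:\nabla X=\int_{\partial\Omega}(h^2-e)\,X\cdot\nu\qquad\text{for all }X\in C^1(\overline\Omega,\mathbb R^2).\tag{2.3}
$$

### 2.2. The radial vortex

Put $\mathcal E(u;S)=\int_S\{|\nabla u|^2+\frac12(1-|u|^2)^2\}$. Let $U$ be the radial solution of degree one of
$$
-\Delta u=(1-|u|^2)u.\tag{2.4}
$$
It satisfies $1-|U|=O(|y|^{-2})$ and $\nabla|U|=O(|y|^{-3})$. On every disc it minimizes $\mathcal E$ for its own boundary values. Every entire solution of degree one with $\int(1-|u|^2)^2<\infty$ has the form $e^{ic}U(\cdot-p)$. See Mironescu [Mi], and also [GPS].

### 2.3. Green's functions

Let $k$ be measurable on $B=B(z,\ell)$ with $1\le k\le3/2$, and let $\ell\ge8\varepsilon$. Let $G\in H_0^1(B)$ solve $-\mathrm{div}(k\nabla G)=(\pi\varepsilon^2)^{-1}\mathbf 1_{B(z,\varepsilon)}$. The standard estimates for Green's functions [LSW, CL], together with the Caccioppoli and Hölder estimates, give absolute constants $c,C,\alpha>0$ such that
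$$
0\le G\le C\log\frac{4\ell}{\varepsilon+|x-z|}\ \text{ in }B,\qquad G\ge c\log\frac{\ell}{\varepsilon+|x-z|}\ \text{ in }B(z,\ell/2),\tag{2.5}
$$
$$
\int_{B\cap B(x,t)}|\nabla G|^2\le\begin{cases}C\,(1+\log(t/\varepsilon))&\text{if }t\ge\varepsilon,\\ C\,(t/|x-z|)^{2\alpha}&\text{if }\varepsilon\le t\le|x-z|/4.\end{cases}\tag{2.6}
$$

## 3. Stable Solutions: Boundary Behavior and Penetration of the Field

### 3.1. Stable solutions in a half-plane

**Proposition 3.1.** *Let $u$ solve (2.4) in $\{y_2>0\}$, with $|u|\le1$ and $\partial_2u=0$ on $\{y_2=0\}$. Assume that*
$$
\mathcal Q(\phi):=\int_{\{y_2>0\}}\big\{|\nabla\phi|^2-(1-|u|^2)|\phi|^2+2(\mathrm{Re}\,\bar u\phi)^2\big\}\ge0\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^2,\mathbb C).
$$
*Then $u=\sqrt{1-k^2}\,e^{i(ky_1+c)}$ with constants $c$ and $k$, where $k^2\le1/3$.*

**Proof.** *Step 1.* The even extension of $u$ is an entire solution. It is therefore real analytic and has bounded derivatives. The function $w=\partial_2u$ solves the linearized equation and vanishes on $\{y_2=0\}$. Hence
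$$
\mathcal Q(\zeta w)=\int|\nabla\zeta|^2|w|^2
$$
for every real cutoff $\zeta$. Choose logarithmic cutoffs $\zeta_n$ equal to $1$ on $B_n$, with $\int|\nabla\zeta_n|^2\to0$. For fixed $\phi$ and large $n$, the Cauchy–Schwarz inequality for $\mathcal Q$ gives
$$
\Big|\mathrm{Re}\int_{\{y_2=0\}}\bar\phi\,\partial_2w\Big|=|\mathcal Q(\zeta_nw,\phi)|\le\mathcal Q(\zeta_nw)^{1/2}\mathcal Q(\phi)^{1/2}\to0 .
$$
So $w$ has zero Cauchy data, and $w\equiv0$ by analyticity. Thus $u=u(y_1)$. Testing with $\phi(y_1)\chi(y_2/T)$ and letting $T\to\infty$ shows that $u$ is stable on $\mathbb R$.

*Step 2.* The current $j=\mathrm{Im}(\bar uu')$ is constant. If $j=0$, we may assume that $u$ is real. Imaginary variations give $\int\chi'^2\ge\int(1-u^2)\chi^2$ for real $\chi$. Letting $\chi\to1$ we get $u^2\equiv1$.

*Step 3.* Let $j\ne0$. Then $f=|u|$ is bounded away from zero and solves $f''=j^2f^{-3}-f+f^3$. For $\phi=(\alpha+i\beta)u$, integration by parts gives
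$$
\mathcal Q(\phi)=\int_{\mathbb R}\{\rho\alpha'^2+2\rho^2\alpha^2+\rho\beta'^2+4j\alpha\beta'\}.
$$
Take $\alpha=\chi/f$ with $\chi\in C_c^\infty(\mathbb R)$, and $\beta'=-2j\alpha/\rho$. The function $\beta$ is constant near $\pm\infty$, so it can be cut off at arbitrarily small cost. We obtain
$$
\int_{\mathbb R}\{\chi'^2+(3f^2-1-3j^2f^{-4})\chi^2\}\ge0.\tag{3.1}
$$
The bounded function $f'$ solves the linear equation associated with (3.1). If $f'(y_0)=0$, the argument of Step 1 applied to $f'\mathbf 1_{\{y_1>y_0\}}$ gives $f''(y_0)=0$. Then $f$ is constant.

In every case, therefore, $f$ is monotone. The limits $\rho_\pm$ of $f^2$ at $\pm\infty$ satisfy $\rho_\pm^2(1-\rho_\pm)=j^2$. The potential in (3.1) tends to $6\rho_\pm-4$, which must be nonnegative. Since $\rho^2(1-\rho)$ is strictly decreasing on $[2/3,1]$, we get $\rho_+=\rho_-\ge2/3$. So $f$ is constant and the conclusion follows. ∎

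### 3.2. Behavior on the boundary

**Theorem 3.2.** *Given $h_0,\delta>0$, there is $\kappa_0=\kappa_0(\Omega,h_0,\delta)$ with the following property. If $\kappa\ge\kappa_0$, $0<\lambda\le1$ and $0\le h\le h_0$, then every stable solution of (1.1) satisfies*
$$
|\psi|^2\ge\tfrac23-\delta,\qquad|J|^2\le\tfrac4{27}+\delta,\qquad e\le\tfrac5{18}+\delta\qquad\text{on }\partial\Omega .
$$

**Proof.** Suppose one of the inequalities fails at $x_n\in\partial\Omega$ along a sequence with $\kappa_n\to\infty$. Use the variables $y=\kappa_n(x-x_n)/\lambda_n$, rotated so that the rescaled domains $\Omega_n$ converge smoothly to $\{y_2>0\}$. In these variables
$$
D=\nabla_y-iA,\qquad\mathrm{curl}_yA=H/\kappa_n,\qquad|\nabla_yH|\le|D\psi|/\kappa_n .
$$
Multiplying the equation by $\zeta^2\bar\psi$ gives $\int\zeta^2|D\psi|^2\le C\int(\zeta^2+|\nabla\zeta|^2)$. Since $H=h$ on the boundary, $H$ is bounded in $H^1(\Omega_n\cap B_T)$ for each $T$. So $\mathrm{curl}_yA\to0$ in every $L^p(\Omega_n\cap B_T)$ with $p<\infty$.

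Take uniformly smooth, bounded, simply connected subdomains of $\Omega_n$ containing $\Omega_n\cap B_T$. There we choose the gauge $A=\nabla^\perp z$, with $z=0$ on the boundary. Then $\mathrm{div}A=0$, $A\cdot\nu=0$, and $A\to0$ in $W^{1,p}$. The $W^{2,p}$ estimates for the Neumann problem and a diagonal argument show that a subsequence of $\psi$ converges in $C^1_{\rm loc}$, up to the boundary, to a solution $u$ of (2.4).

Inequality (2.2) passes to the limit, so Proposition 3.1 applies. For the limit we have
$$
\rho=1-k^2\ge\tfrac23,\qquad|J|^2=\rho^2(1-\rho)\le\tfrac4{27},\qquad e=\tfrac12(1-\rho^2)\le\tfrac5{18}.
$$
This is a contradiction. ∎

### 3.3. Penetration of the field

**Theorem 3.3.** *Under the assumptions of Theorem 3.2, every stable solution has the following properties.*

(i) *If $\Omega$ is star-shaped, then $\langle H^2\rangle_\Omega\ge h^2-\frac5{18}-\delta$.*

(ii) *For general $\Omega$,*
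$$
h^2-\tfrac5{18}-\delta-C(\Omega)\int_\Omega(1-\rho)\ \le\ \langle H^2\rangle_\Omega\ \le\ h^2+C(\Omega)\int_\Omega(1-\rho).
$$

**Proof.** For (i), choose the origin so that $x\cdot\nu\ge0$ on $\partial\Omega$, and take $X=x$ in (2.3). Since $\mathrm{tr}\,\mathbf T=2(H^2-V)$, Theorem 3.2 gives
$$
2\int_\Omega(H^2-V)=\int_{\partial\Omega}(h^2-e)\,x\cdot\nu\ge2|\Omega|\big(h^2-\tfrac5{18}-\delta\big).
$$
For (ii), take $X=\nabla\chi$, where $\Delta\chi=1$ in $\Omega$ and $\partial_\nu\chi=|\Omega|/|\partial\Omega|$ on $\partial\Omega$. By (2.3) and (2.1),
$$
\big|\langle H^2\rangle_\Omega-h^2+\langle e\rangle_{\partial\Omega}\big|\le C\int_\Omega e\le C\int_\Omega(1-\rho).
$$
Now use $0\le e\le\frac5{18}+\delta$ on $\partial\Omega$. ∎

## 4. The Limiting Problem

In Sections 4 and 5 we assume
$$
0<b<h<\sqrt{b^2+5/18},\tag{4.1}
$$
and we work in the dilated domain $\omega=\lambda^{-1}\Omega$. As in [P], define $F$ by the rule that $m=F(p^2)p$ if and only if $p=(1-m^2)m$, for $0\le m<1/\sqrt3$. The problem is
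$$
H_*\ge b,\qquad\mathrm{div}\big(F(|\nabla H_*|^2)\nabla H_*\big)=H_*-\mu_*\ \text{ in }\omega,\qquad H_*=h\ \text{ on }\partial\omega,\tag{4.2}
$$
where $\mu_*=b\mathbf 1_\Lambda$ and $\Lambda=\{H_*=b\}$.

**Lemma 4.1.** *There is $m_0<1/\sqrt3$, depending only on $b$ and $h$, such that for small $\lambda$ problem (4.2) has a solution $H_*\in C^{1,1}(\overline\omega)$ with*
$$
H_*\le h,\qquad|\nabla H_*|\le p_0:=m_0(1-m_0^2),\qquad|\omega\setminus\Lambda|\le|\partial\omega|/b .
$$

**Proof.** The function $m^2-m^4/2$ increases from $0$ to $5/18$ on $[0,1/\sqrt3]$. By (4.1) we can choose $\eta>0$ and $m_0<1/\sqrt3$ with
$$
m_0^2-m_0^4/2=(1+\eta)(h^2-b^2).
$$
Choose a smooth radial function $\Gamma$ on $\mathbb R^2$, with Hessian bounded and uniformly positive, such that $\nabla\Gamma(p)=F(|p|^2)p$ for $|p|\le p_0$. Let $H_*$ minimize $\int_\omega\{\Gamma(\nabla H)+H^2/2\}$ under the conditions $H\ge b$ in $\omega$ and $H=h$ on $\partial\omega$. Then $H_*\le h$. By [BK] in the interior and Schauder theory near $\partial\omega$, we have $H_*\in C^{1,1}(\overline\omega)$ and $\mathrm{div}\,\nabla\Gamma(\nabla H_*)=H_*-\mu_*$.

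To bound the gradient, solve
$$
g'=-m(1-m^2),\qquad m'=-(1+\eta)g,\qquad g(0)=h,\quad m(0)=m_0 .
$$
Then $m^2-m^4/2=(1+\eta)(g^2-b^2)$. So $(g,m)$ reaches $(b,0)$ at some $d_0\le m_0/b$.

Let $d=\mathrm{dist}(\cdot,\partial\omega)$. For small $\lambda$ it is smooth on $\{d\le d_0\}$, with $|\Delta d|\le C\lambda$. In this strip
$$
\mathrm{div}\,\nabla\Gamma\big(\nabla[g(d)]\big)=(1+\eta)g-m\Delta d\ge g .
$$
By comparison $g(d)\le H_*$ there. Hence $|\nabla H_*|\le p_0$ on $\partial\omega$.

In $\omega\setminus\Lambda$ each directional derivative $w$ of $H_*$ solves $\mathrm{div}(\nabla^2\Gamma\,\nabla w)=w$, and $w=0$ on $\Lambda$. The maximum principle gives $|\nabla H_*|\le p_0$ in $\omega$, so (4.2) holds. Integrating the equation gives $b|\omega\setminus\Lambda|\le m_0|\partial\omega|$. ∎

In particular $\Lambda\neq\emptyset$ for small $\lambda$. We put
$$
J_*=\nabla^\perp H_*,\qquad\rho_*=f_*^2=1/F(|J_*|^2),\qquad Q_*=J_*/\rho_* .
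$$
These functions are Lipschitz, and
$$
\rho_*=1-|Q_*|^2\ge\tfrac23+3c_0,\qquad\mathrm{curl}\,Q_*=H_*-\mu_*,\qquad|Q_*|^2\le C(H_*-b).\tag{4.3}
$$
Here $c_0=c_0(b,h)\in(0,1/18]$. The last inequality holds because $H_*-b$ is a nonnegative $C^{1,1}$ function which is positive on $\partial\omega$.

## 5. Stable Solutions with Vortices: Existence

**Theorem 5.1.** *Assume (4.1). There are $\lambda_0,c_1,C_*>0$, depending on $\Omega,b,h$, with the following property. For $\lambda<\lambda_0$ and $\kappa>\kappa_0(\Omega,b,h,\lambda)$, system (1.1) has a solution $(\psi,A)$ such that:*

(i) *$\mathcal G[\psi+\phi,A']\ge\mathcal G[\psi,A]$ for all $A'\in H^1$ and all $\phi\in H^1$ with $\|\phi\|_{L^\infty}\le c_1$. In particular the solution is stable.*

(ii) *$\psi$ has exactly $N$ zeros, each of degree one, and $\big|2\pi\lambda^2N/\kappa-b|\Omega|\big|\le C_*\lambda$.*

(iii) *$\int_\Omega\{(1-|\psi|^2)^2+(H-b)^2\}\le C_*\lambda$.*

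For the proof we fix $\lambda$ as in Lemma 4.1 and put $\varepsilon=1/\kappa$. After the dilation to $\omega$ we have $D=\varepsilon\nabla-iA$ and $H=\mathrm{curl}\,A$, and the energy is $E=\int_\omega\{e+(H-h)^2\}$. Constants may depend on $\Omega,b,h,\lambda$, but not on $\varepsilon$, which is always small.

### 5.1. A constrained problem

Fix $R\ge8$ such that $|U(y)|^2\ge5/6$ for $|y|\ge R/4$. Put
$$
L=\log(1/\varepsilon),\qquad s=\sqrt\varepsilon/L,\qquad K=\{H_*\le b+\varepsilon^{1/10}\}.
$$
The set $K$ stays at a fixed positive distance from $\partial\omega$. By (4.3),
$$
1-\rho_*=|Q_*|^2\le C\varepsilon^{1/10}\qquad\text{within distance }3\sqrt\varepsilon\text{ of }K.\tag{5.1}
$$

Tile the plane by squares $S$ of side $\varepsilon^{1/4}$. In each square place $\lfloor\mu_*(S)/2\pi\varepsilon\rfloor$ points, at distance at least $c\sqrt\varepsilon$ from each other and from $\partial S$. We call these the *trial points*, and $N$ is their total number. They satisfy $H_*-b\le C\varepsilon^{1/2}$, and
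$$
\big|2\pi\varepsilon N-b|\Lambda|\big|\le C\varepsilon^{1/2}.\tag{5.2}
$$

For $a=(a_1,\dots,a_N)$ put $O_i=B(a_i,R\varepsilon)$ and $\omega_a=\omega\setminus\bigcup\overline{O_i}$. We call the $a_i$ *centers*. A triple $(a,\psi,A)$ with $\psi,A\in H^1(\omega)$ is *admissible* if:

1. $a_i\in K$ and $|a_i-a_j|\ge s$ for $i\ne j$;
2. $|\psi|^2\ge2/3$ almost everywhere in $\omega_a$;
3. $\psi/|\psi|$ has degree one on each annulus $R\varepsilon<|x-a_i|<s/2$.

Let $\theta_i=\arg(x-a_i)$. Let $g_i$ be the radial function with $\Delta g_i=2\pi\mathbf 1_{O_i}/|O_i|$ and $g_i=\log|x-a_i|$ outside $O_i$. Put $\mu=\varepsilon\sum_i\Delta g_i$. We shall use three constructions.

*(a) Spreading.* Spread the mass $2\pi\varepsilon$ of $\mu$ on $O_i$ uniformly over $B(a_i,\sigma)$, where $R\varepsilon\le\sigma\le1$. The difference of the two measures is the divergence of a radial field supported in $B(a_i,\sigma)$. The squared $L^2$ norm of this field is at most $C\varepsilon^2L$.

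*(b) Extension.* Let $(a,\psi,A)$ be admissible with $\|H\|_{L^2}\le C$, and put $Q=J/\rho$ on $\omega_a$. On $O_i^+=B(a_i,2R\varepsilon)$ choose the gauge $A=\nabla^\perp z$ with $z\in H_0^1(O_i^+)$, so that $\|A\|_{L^2(O_i^+)}\le C\varepsilon$. On $O_i^+\setminus O_i$ write $\psi=fe^{i(\theta_i+\varphi)}$. Extend $\varphi$ to $O_i$ with comparable Dirichlet integral, and set $Q=A-\varepsilon\nabla\varphi-\varepsilon\nabla^\perp g_i$ there. Then
$$
\mathrm{curl}\,Q=H-\mu\ \text{ in }\omega,\qquad\int_{O_i}|Q|^2\le C\Big(\varepsilon^2+\int_{O_i^+\setminus O_i}|Q|^2\Big).\tag{5.3}
$$

*(c) Insertion of cores.* Conversely, let $A$, $f$ and $Q$ be given, with $2/3\le f^2\le2$ and $\mathrm{curl}\,Q=H-\mu$. Write $A-Q-\varepsilon\sum\nabla^\perp g_i=\varepsilon\nabla\varphi$ and put
$$
\psi=fe^{i\varphi}\prod_i\min\Big\{1,\frac{|x-a_i|}{R\varepsilon}\Big\}e^{i\theta_i}.
$$
This map satisfies conditions 2 and 3. On $\omega_a$ we have $|\psi|=f$ and $J/\rho=Q$. Moreover
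$$
\int_{O_i}e\le C\varepsilon^2+C\int_{O_i}(|Q|^2+\varepsilon^2|\nabla f|^2).\tag{5.4}
$$
The same construction can be made in any ball whose boundary avoids the discs $O_i$.

We now define a *relative energy density* $e_*$. In the discs $O_i$ we put $e_*=e$. On $\omega_a$ we put
$$
e_*=\varepsilon^2|\nabla f|^2+\rho\Big|Q-\frac{J_*}\rho\Big|^2+W(\rho),\qquad W(\rho)=\frac{(1-\rho)^2}2-\frac{|J_*|^2}\rho-w_*,
$$
where $w_*(x)$ is chosen so that $W(\rho_*)=0$. Note that $\rho^2W'(\rho)=\rho_*^2(1-\rho_*)-\rho^2(1-\rho)$. By (4.3), $W$ is therefore comparable to $(\rho-\rho_*)^2$ for $2/3\le\rho\le2$. Hence on $\omega_a$,
$$
e=e_*+2J_*\cdot Q+w_*,\qquad e_*\asymp\varepsilon^2|\nabla f|^2+(\rho-\rho_*)^2+|Q-Q_*|^2.\tag{5.5}
$$

**Lemma 5.2.** *The energy $E$ has a minimizer $(a,\psi,A)$ among admissible triples, with $|\psi|\le1$ and $A$ in the Coulomb gauge. It satisfies $J=\nabla^\perp H$ in $\omega$, $H=h$ on $\partial\omega$, and*
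$$
\|H\|_{H^1}+\|A\|_{L^\infty}\le C,\qquad\int_\omega\{e_*+(H-H_*)^2\}\le C\varepsilon^{1/2}.\tag{5.6}
$$

**Proof.** Since $\int_\omega J_*\cdot Q=-\int_\omega(H_*-h)(H-\mu)$, identity (5.5) gives
$$
E=C_N+\int_\omega\{e_*+(H-H_*)^2+2(H_*-b)\mu\}-\sum_i\int_{O_i}(2J_*\cdot Q+w_*).\tag{5.7}
$$
The number $C_N$ is bounded, and is the same for all admissible triples. This is a nonlinear form of the splitting used in [SS2, CS].

Take the trial points as centers. Choose $A$ with $\mathrm{curl}\,A=H_*$, and apply (c) with $f=f_*$ and $Q=Q_*+\nabla^\perp z$, where $z\in H_0^1(\omega)$ solves $\Delta z=\mu_*-\mu$. Spread $\mu$ to a radius $c\sqrt\varepsilon/2$. Its difference from $\mu_*$ is then bounded, and has mean $O(\varepsilon^{1/2})$ on each square. By (a) and the Poincaré inequality on the squares,
$$
\|\nabla z\|_{L^2}^2\le C(\varepsilon^{1/2}+N\varepsilon^2L)\le C\varepsilon^{1/2}.
$$
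So (5.4), (5.5) and (5.7) give $\inf E\le C_N+C\varepsilon^{1/2}$.

Conditions 1–3 are preserved when the centers converge and $\psi$ converges weakly in $H^1$. The direct method in the Coulomb gauge thus gives a minimizer, and truncation gives $|\psi|\le1$. As $A$ is unconstrained, the equation for $H$ holds. It gives the first estimate in (5.6).

By (5.3), (5.5) and $N\le C/\varepsilon$, the last sum in (5.7) is bounded in absolute value by $C\varepsilon+\frac12\int e_*$. Since $(H_*-b)\mu\ge0$, the second estimate follows. ∎

From now on $(a,\psi,A)$ denotes this minimizer.

### 5.2. Decay of the relative energy

Let $n(x,t)$ be the number of centers in $B(x,2t)$, so that $n(x,t)\le C(1+t^2/s^2)$. Put
$$
\mathcal X(x,t)=\frac1{t^2}\int_{\omega\cap B(x,t)}e_*,\qquad\delta(x,t)=t+n(x,t)\frac{\varepsilon^2L}{t^2}.
$$
In the next lemma, for $x\in\partial\omega$ we understand $\omega\cap B(x,t)$ as a half-disc in boundary normal coordinates. This only affects constants.

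**Lemma 5.3.** *There is $C_0\ge2$ such that for each $\vartheta\in(0,1/4)$ there are $\eta,T,C_1,\varepsilon_0>0$ with the following property. Let $\varepsilon<\varepsilon_0$ and $T\varepsilon\le t\le\varepsilon^{1/8}$, and let either $x\in\partial\omega$ or $B(x,t)\subset\omega$. If $\mathcal X(x,t)\le\eta$, then*
$$
\mathcal X(x,\vartheta t)\le C_0\,\mathcal X(x,t)+C_1\,\delta(x,t).
$$

The proof is given in Appendix A.

Let $\gamma=1/100$, and fix $\vartheta$ so that $C_0\le\vartheta^{-\gamma}$. We iterate the lemma, using
$$
\delta(x,t)\le t+C\varepsilon L^3+C\varepsilon^2L/t^2 .
$$
For $x$ near $\partial\omega$, we first iterate about the nearest boundary point, down to the scale $\mathrm{dist}(x,\partial\omega)$, and then about $x$. For all $x\in\overline\omega$ and $T\varepsilon\le t\le t_1\le\varepsilon^{1/8}$ this gives
$$
\mathcal X(x,t)\le C\Big(\frac{t_1}t\Big)^\gamma\big(\mathcal X(x,t_1)+t_1+\varepsilon L^3\big)+C\frac{\varepsilon^2L}{t^2},\tag{5.8}
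$$
provided the right side is below a fixed small constant. *If $n(x,t_1)=0$, the last term is omitted, both from the estimate and from the proviso.*

By (5.6), $\mathcal X(x,\varepsilon^{1/8})\le C\varepsilon^{1/4}$. Hence
$$
\mathcal X(x,t)\le C\big(\varepsilon^{1/10}+\varepsilon^2L/t^2\big)\qquad\text{for }\varepsilon L\le t\le\varepsilon^{1/8}.\tag{5.9}
$$

### 5.3. The vortex cores

Let $d(x)=\min_i|x-a_i|$.

**Lemma 5.4.** (i) *Take any sequence $\varepsilon\to0$ and any choice of the index $i$. In a suitable gauge, a subsequence of $u(y)=\psi(a_i+\varepsilon y)$ converges strongly in $H^1_{\rm loc}$ to $e^{ic}U(y-p)$, with $|p|\le R$.*

(ii) *For all $x\in\overline\omega$,*
$$
\mathcal X(x,\varepsilon)\le C\Big(\frac\varepsilon{\varepsilon+d(x)}+\varepsilon^{1/50}\Big).\tag{5.10}
$$

**Proof.** *Step 1. Removal of the magnetic field.* Let $t_1=\varepsilon^{39/40}$ and $T_1=t_1/\varepsilon$. By (5.1) and (5.5), on $B(a_i,t_1)$ we have
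$$
e\le C(e_*+\varepsilon^{1/10}),\qquad e_*\le C(e+\varepsilon^{1/10}).
$$
So (5.9) gives $\int_{B(a_i,t_1)}e\le C\varepsilon^2L$.

On this disc choose the gauge $A=\nabla^\perp z$ with $z=0$ on the boundary. Since $\|H\|_{L^4}\le C$, we have $|A|^2\le Ct_1$, and so $\int_{B_{T_1}}|A|^2dy\le C\varepsilon^{37/40}$. Hence $\mathcal E(u;B_{T_1})\le CL$. Also, $u$ minimizes $\mathcal E(\cdot;B_{T_1})$ up to $o(1)$ among maps with the same boundary values that satisfy conditions 2 and 3.

*Step 2. Comparison with $U$.* For $|y|>R$ write $u=fe^{i(\arg y+\varphi)}$, and put
$$
\Xi(r)=r\int_{\partial B_r}\{|\nabla f|^2+|\nabla\varphi|^2+V\}+r^{-2}.
$$
Let $r\ge2R$, and let $c$ be the mean of $\varphi$ on $\partial B_r$. We can connect $u|_{\partial B_r}$ to $e^{ic}U$ across either $B_r\setminus B_{r/2}$ or $B_{2r}\setminus B_r$, by interpolating modulus and phase linearly. The squared modulus stays in $[2/3,1]$, and the energy in the annulus is at most $2\pi\log2+C\Xi(r)$.

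The inner interpolation gives an admissible competitor. The outer one allows us to use the minimality of $U$. Thus, for every $\tilde u$ equal to $u$ on $\partial B_r$, with no constraint inside,
$$
\mathcal E(u;B_r)\le\mathcal E(U;B_r)+C\Xi(r)+o(1),\qquad\mathcal E(U;B_r)\le\mathcal E(\tilde u;B_r)+C\Xi(r).\tag{5.11}
$$

*Step 3. Bounded excess.* Since $\log T_1=L/40$, there is $T_2\in[T_1^{1/2},T_1]$ with $\Xi(T_2)\le C$. By (5.11), $\mathcal E(u;B_{T_2})\le2\pi\log T_2+C$.

For $|y|>R$, with $\partial_\tau$ the unit tangential derivative on circles,
$$
\rho|\nabla(\arg y+\varphi)|^2\ge\frac1{|y|^2}+\frac{2\partial_\tau\varphi}{|y|}+\frac23|\nabla\varphi|^2-\frac{1-\rho}{|y|^2}-\frac{2(1-\rho)|\nabla\varphi|}{|y|}.
$$
The second term integrates to zero on circles. As $R\ge8$, the sum of the last two terms is at least $-\frac12V-\frac18|\nabla\varphi|^2-C|y|^{-4}$. Therefore
$$
\mathcal E(u;B_R)+\int_{B_{T_2}\setminus B_R}\{|\nabla f|^2+|\nabla\varphi|^2+V\}\le C.\tag{5.12}
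$$

*Step 4. Proof of (i).* Fix a large $M$. By (5.12), there is $r\in[M,M^2]$ with $\Xi(r)\le C/\log M$. By (5.11), on every fixed disc $u$ minimizes $\mathcal E$ *without constraint*, up to an error that tends to zero with $\varepsilon$.

The usual gluing argument then shows that a subsequence converges strongly in $H^1_{\rm loc}$ to a local minimizer. By (5.12) and conditions 2 and 3, the limit has finite potential energy and degree one, and has no zero outside $\overline{B_R}$. Now (i) follows from Section 2.2.

*Step 5. Proof of (ii).* Let $T_3$ be a large constant. If $d(x)\le T_3\varepsilon$, then (5.10) follows from (5.12).

If $T_3\varepsilon\le d(x)\le\varepsilon^{79/80}/2$, then (5.12) gives $\mathcal X(x,d/4)\le C(\varepsilon^2/d^2+\varepsilon^{1/10})$. We apply (5.8), without its last term, from the radius $d/4$ down to $T\varepsilon$.

If $d(x)\ge\varepsilon^{79/80}/2$, we start instead from the radius $\varepsilon^{79/80}/8$. There (5.9) gives $\mathcal X\le C\varepsilon^{1/40}L$. In both cases we obtain (5.10). ∎

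**Lemma 5.5.** *There are points $a_i'$ with $|a_i'-a_i|\le R\varepsilon$ such that, outside $\bigcup B(a_i',R\varepsilon/2)$, the map $\psi$ is of class $C^1$ and satisfies $|\psi|^2\ge\frac23+c_0$ and $|D\psi|\le C$.*

**Proof.** We use the Coulomb gauge. Let $\alpha>0$ be small, and choose $T_4$ large depending on $\alpha$. Where $d(x)\ge T_4\varepsilon$ we use (5.10). Elsewhere we use Lemma 5.4(i), with $a_i'=a_i+\varepsilon p$. For small $\varepsilon$, every $x$ in the region considered then has two properties:

- $\int_{\omega\cap B(x,2\alpha\varepsilon)}|\nabla\psi|^2\le C\alpha^2$, with $C$ independent of $\alpha$;
- $|\psi|^2\ge\frac23+2c_0$ on at least nine tenths of $\omega\cap B(x,2\alpha\varepsilon)$.

Suppose that $x\in\partial\omega$ or $B(x,2\alpha\varepsilon)\subset\omega$. The remaining points are covered by boundary balls with $4\alpha$ in place of $\alpha$. We can choose $r\in[\alpha\varepsilon,2\alpha\varepsilon]$ and $z_0\in\mathbb C$, with $|z_0|^2\ge\frac23+2c_0$, such that on $\Sigma=\omega\cap\partial B(x,r)$
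$$
r\int_\Sigma|\nabla\psi|^2\le C\alpha^2,\qquad|\psi-z_0|\le C\alpha .
$$

Let $\psi'$ minimize $\int e$ on $B=\omega\cap B(x,r)$, with $A$ fixed, under the sole condition $\psi'=\psi$ on $\Sigma$. For small $\alpha$ this problem is strictly convex, by the diamagnetic and Poincaré inequalities. We have $|\psi'|\le1$. Comparison with the conical extension of the boundary values gives $\|\nabla\psi'\|_{L^2(B)}\le C\alpha$.

The equation for $\psi'$ now gives $\|\Delta\psi'\|_{L^2(B)}\le C\alpha/\varepsilon$, with $\partial_\nu\psi'=0$ on the part of $\partial B$ in $\partial\omega$. Hence
$$
\sup_B|\psi'-z_0|\le\sup_\Sigma|\psi-z_0|+Cr\|\Delta\psi'\|_{L^2(B)}\le C\alpha .
$$
Fix $\alpha$ so small that this implies $|\psi'|^2\ge\frac23+c_0$.

Replacing $\psi$ by $\psi'$ in $B$ then preserves admissibility. By minimality and strict convexity, $\psi=\psi'$ in $B$. Elliptic estimates give the bound for $D\psi$ on a smaller ball. ∎

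### 5.4. Separation of the centers

**Lemma 5.6.** *For all $i$ and all $j\ne i$, we have $H_*(a_i)\le b+C\varepsilon^{1/8}$ and $|a_i-a_j|>2s$.*

**Proof.** We adapt an argument of Lieb for Coulomb gases; see [RS, CJ]. Fix $i$ and put $\Phi=H+\varepsilon g_i$. Let $\overline H(x)$ and $\overline\Phi(x)$ be the means of $H$ and $\Phi$ on $\omega\cap B(x,\varepsilon)$.

By (5.10), the mean of $|\nabla H|^2=|J|^2$ is bounded on every ball of radius at least $\varepsilon$. By (5.6), the mean of $|H-H_*|$ on a ball of radius $\varepsilon^{1/8}$ is at most $C\varepsilon^{1/8}$. Summing the Poincaré inequality over dyadic radii gives
$$
|\overline H-H_*|+|\overline\Phi-H_*|\le C\varepsilon^{1/8}\quad\text{on }\overline\omega.\tag{5.13}
$$

*Step 1. Moving one vortex.* Let $y\in K$ satisfy $|y-a_j|\ge s$ for all $j\ne i$. We claim that
$$
\overline\Phi(a_i)\le\overline\Phi(y)+C\varepsilon.\tag{5.14}
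$$
This is clear if $|y-a_i|\le8R\varepsilon$. Otherwise let $\theta_y=\arg(x-y)$, and outside $B(a_i,3R\varepsilon)$ put
$$
\psi'=\psi\,e^{i(\theta_y-\theta_i)}\min\{1,|x-y|/\varepsilon\}.
$$
On $\partial B(a_i,3R\varepsilon)$ this map has degree zero. By Lemma 5.5 it extends to the inside with $2/3\le|\psi'|^2\le1$ and $|\nabla\psi'|\le C/\varepsilon$. With $a_i$ replaced by $y$, the new triple is admissible.

Let $Z$ be the field $-\varepsilon\nabla(\theta_y-\theta_i)$ with its two singularities spread uniformly over discs of radius $\varepsilon$. Outside $B(a_i,3R\varepsilon)\cup B(y,\varepsilon)$, the density $e$ changes by $2J\cdot Z+\rho|Z|^2$. These two discs contribute $O(\varepsilon^2)$. Since $J=\nabla^\perp(H-h)$ and $\rho\le1$,
$$
\int_\omega J\cdot Z=2\pi\varepsilon\big(\overline H(y)-\overline H(a_i)\big),\qquad\int_\omega\rho|Z|^2\le4\pi\varepsilon^2\log\frac{|y-a_i|}\varepsilon+C\varepsilon^2 .
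$$
The change of energy is nonnegative, which gives (5.14).

*Step 2. A mean value inequality.* Let $z\in K$ satisfy $|z-a_j|\le2s$ for some $j\ne i$. We claim that
$$
\overline\Phi(z)\ge\min_{\overline\omega}\overline\Phi+c\,\varepsilon\log L-C\varepsilon.\tag{5.15}
$$
At most $CL^2$ centers lie in $B(z,4\sqrt\varepsilon)$. So we can choose $\ell\in[\sqrt\varepsilon,2\sqrt\varepsilon]$ such that the boundary of $B=B(z,\ell)$ has distance at least $4R\varepsilon$ from every center. By Lemma 5.5, $\Phi\ge\min\overline\Phi-C\varepsilon$ on $\partial B$.

Let $k=1/\rho$ on $\omega_a$, and $k=1$ in the discs $O_l$. By (5.3) and (5.10),
$$
\mathrm{div}(k\nabla H+Y)=H-\mu,
$$
where $Y$ is supported in the discs and $\|Y\|_{L^2(O_l)}\le C\varepsilon$. With $\mu'=\mu-\varepsilon\Delta g_i\ge0$ we get
$$
-\mathrm{div}(k\nabla\Phi)=\mu'-H+\mathrm{div}\big(Y-\varepsilon(k-1)\nabla g_i\big).
$$
Let $G$ be as in Section 2.3. Testing with $G$ and using the maximum principle, we find
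$$
\overline\Phi(z)\ge\min_{\partial B}\Phi+\int_BG\mu'-\int_BG|H|-\int_B|Y||\nabla G|-\varepsilon\int_B|k-1||\nabla g_i||\nabla G| .
$$
We estimate the four integrals.

By (2.5), the disc $O_j$ alone contributes at least $c\varepsilon\log L-C\varepsilon$ to the first. The means of $|H|$ on discs of radius $\varepsilon$ are bounded, so the second is at most $C\ell^2\le C\varepsilon$. At most one center is closer to $z$ than $s/2$. So by (2.6) the third is at most
$$
C\varepsilon+CL^2\varepsilon(\varepsilon/s)^\alpha\le C\varepsilon .
$$

For the fourth, (5.1) and (5.10) show that the mean of $|k-1|^2$ on $B(x,\varepsilon)$ is at most $C\big(\varepsilon/(\varepsilon+d(x))+\varepsilon^{1/50}\big)$ for $x\in B$. Also $|\nabla g_i|\le C/(\varepsilon+|x-a_i|)$. The integral of $|k-1|^2|\nabla g_i|^2$ is therefore at most:

- $C(\varepsilon/t+\varepsilon^{1/50})$ over the part of $B$ where $\varepsilon+|x-a_i|\asymp t$, for each dyadic $t\in[\varepsilon,s/4]$;
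- $CL^2\varepsilon^{1/50}$ over the rest of $B$.

By the Cauchy–Schwarz inequality and (2.6), the fourth integral is at most
$$
C\sum_t\big(\varepsilon/t+\varepsilon^{1/50}\big)^{1/2}\big(1+\log(t/\varepsilon)\big)^{1/2}+CL^{3/2}\varepsilon^{1/100}\le C .
$$
This proves (5.15).

*Step 3.* Let $y$ minimize $\overline\Phi$ on $\overline\omega$. Since $\min H_*=b$, (5.13) shows that $y\in K$. Since $\log L\to\infty$, (5.15) shows that $|y-a_j|>2s$ for all $j\ne i$. So (5.14) gives
$$
\overline\Phi(a_i)\le\min\overline\Phi+C\varepsilon .
$$
The first assertion now follows from (5.13), and the second from (5.15) with $z=a_i$. ∎

### 5.5. Proof of Theorem 5.1

By Lemma 5.6, the points $a_i'$ of Lemma 5.5 satisfy condition 1. Put $c_1=(\frac23+c_0)^{1/2}-(\frac23)^{1/2}$. By Lemma 5.5, the triple $(a',\psi+\phi,A')$ is admissible for every $A'$ whenever $\|\phi\|_{L^\infty}\le c_1$. This proves (i), and shows that $(\psi,A)$ solves (1.1) in the whole domain.

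The convergence in Lemma 5.4(i) therefore holds in $C^1_{\rm loc}$. The zero of $U$ is nondegenerate, so $\psi$ has exactly one zero near each center, and it has degree one. With (5.2) and Lemma 4.1 this gives (ii).

Finally, $\rho_*=1$ and $H_*=b$ on $\Lambda$, and $\lambda^2|\omega\setminus\Lambda|\le\lambda|\partial\Omega|/b$. So (iii) follows from (5.5) and (5.6) for large $\kappa$. ∎

## 6. The Hysteresis Loop and the Superheating Field

**Theorem 6.1.** *For every bounded, smooth, simply connected $\Omega\subset\mathbb R^2$,*
$$
\mathcal L=\big\{(h,b):\ 0\le b\le h\le\sqrt{b^2+5/18}\,\big\}.
$$

**Proof.** If $(h,b)\in\mathcal L$, then Theorem 3.3(ii) gives $h^2-5/18\le b^2\le h^2$.

Conversely, let $h>0$. Every $b$ in the nonempty open interval
$$
I=\Big(\sqrt{(h^2-5/18)_+}\,,\ h\Big)
$$
satisfies (4.1). So $(h,b)\in\mathcal L$ by Theorem 5.1. The endpoints of $I$ are obtained by a diagonal choice. For $h=b=0$ take $\psi=1$ and $A=0$. ∎

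**Theorem 6.2.** *Assume in addition that $\Omega$ is star-shaped. Let $M(h,\lambda,\kappa)$ be the infimum of $\langle H^2\rangle_\Omega$ over all stable solutions of (1.1). Then for every $h\ge0$,*
$$
\lim_{\lambda\to0}\liminf_{\kappa\to\infty}M(h,\lambda,\kappa)=\lim_{\lambda\to0}\limsup_{\kappa\to\infty}M(h,\lambda,\kappa)=\big(h^2-\tfrac5{18}\big)_+ .
$$
*In particular, there are stable solutions with $\kappa_n\to\infty$ and $H_n\to0$ in $L^2(\Omega)$ if and only if $h\le H_{\rm S}$.*

**Proof.** The lower bound is Theorem 3.3(i), which is uniform in $\lambda$. For the upper bound, apply Theorem 5.1(iii) with $b\in I$, and let $b$ decrease to the left endpoint of $I$. The case $h=0$ is trivial. ∎

**Remark 6.3.** The necessary conditions of Section 3 require no relation between $\kappa$ and $\lambda$. The construction of Section 5 takes $\kappa$ large for each fixed $\lambda$. We have not proved that every stable solution is macroscopically uniform. In Theorem 6.1 this is part of Definition 1.2, while Theorems 3.2, 3.3 and 6.2 make no such assumption. The corresponding questions for bounded three-dimensional bodies are not settled here.

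## Appendix A. Proof of Lemma 5.3

We use the blow-up method of Evans [E]. The constant $C_0$ is chosen in Step 4, independently of $\vartheta$.

Suppose the lemma fails. Then there is a sequence of balls $B=\omega\cap B(x,t)$ such that, with $\tau^2=\mathcal X(x,t)$, $\delta=\delta(x,t)$ and $n=n(x,t)$,
$$
\varepsilon\to0,\qquad t/\varepsilon\to\infty,\qquad\tau\to0,\qquad\delta/\tau^2\to0,\qquad\mathcal X(x,\vartheta t)>C_0\tau^2 .
$$
In particular $t=o(\tau^2)$ and $n\varepsilon^2=o(t^2\tau^2)$. We may assume that $x\to x_0$.

We rescale $B$ to the unit disc or half-disc $B_1$, and write $B_r$ for the concentric ones. In the boundary case the rescaled coordinate maps tend to an isometry in $C^1$, and $\partial B_r$ means the curved part of the boundary. Put $\tilde e=e_*/\tau^2$ in the new variables, so that $\int_{B_1}\tilde e\le1+o(1)$.

*Step 1. Decomposition.* Let $z\in H_0^1(B)$ solve $\Delta z=H-H_*+\mu_*-\mu$. We have $\int_BH^2\le Ct$. Spreading $\mu$ to the radius $s/2$ gives a density at most $CL^2$. So construction (a) of Section 5.1 yields
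$$
\int_B|\nabla z|^2\le C(t^3+t^4L^4+n\varepsilon^2L)\le Ct^2\delta=o(t^2\tau^2).
$$
By (4.3) and (5.3), $Q-Q_*=\nabla v+\nabla^\perp z$ in $B$ for some function $v$. Set
$$
\tilde v(y)=\frac{v(x+ty)}{t\tau},\qquad\tilde\sigma=\frac{\rho-\rho_*}\tau\,\mathbf 1_{\omega_a},
$$
where $\tilde v$ is normalized to have mean zero on $B_{3/4}$. By (5.3) and (5.5), along a subsequence $\tilde v\rightharpoonup v_\infty$ in $H^1(B_{3/4})$ and $\tilde\sigma\rightharpoonup\sigma_\infty$ in $L^2(B_{3/4})$.

*Step 2. Lower bound.* Let $(\rho_0,Q_0)=(\rho_*,Q_*)(x_0)$. The quadratic part of $e_*$, without its gradient term, is
$$
q(w,\sigma)=\rho_0\Big|w+\frac{\sigma Q_0}{\rho_0}\Big|^2+\frac{3\rho_0-2}{2\rho_0}\,\sigma^2 .
$$
By (4.3) it is positive definite, uniformly in $x_0$.

On the part of $\omega_a$ where $|\rho-\rho_*|\le\tau^{1/2}$, we have $e_*\ge(1-o(1))\,q(Q-Q_*,\rho-\rho_*)$. The rest of $B$ has relative measure $o(1)$, and $e_*\ge0$ there. Hence
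$$
\liminf\int_S\tilde e\ge\int_Sq(\nabla v_\infty,\sigma_\infty)\qquad\text{for every open }S\subset B_{3/4}.\tag{A.1}
$$

*Step 3. Upper bound.* The radii $r$ for which $\partial B_r$ meets a rescaled disc $O_i$ have measure at most
$$
Cn\varepsilon/t\le C(\varepsilon/t+tL^2)\to0 .
$$
So we can choose $r\in(1/2,5/8)$ such that $\partial B_r$ avoids these discs and $\int_{\partial B_r}(\tilde e+|\nabla\tilde v|^2)\le C$. We may assume that $r\to r_\infty$. The traces of $\tilde v$ then converge in $L^2$ to the trace of $v_\infty$ on $\partial B_{r_\infty}$, and this trace belongs to $H^1$.

Let $(v',\sigma')$ be a smooth pair, and let $0<\beta<1/4$. Let $\chi$ be the radial function which vanishes on $B_{(1-\beta)r}$ and increases linearly to $1$ on $\partial B_r$. With $\hat y=ry/|y|$, define on $B_r$
$$
\tilde v^\sharp=v'+\chi\cdot(\tilde v-v')(\hat y),\qquad f^\sharp=(1-\chi)(\rho_*+\tau\sigma')^{1/2}+\chi f(\hat y).
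$$
Then $2/3\le(f^\sharp)^2\le2$ for small $\tau$. Let $v^\sharp$ be $\tilde v^\sharp$ scaled back, and put $Q^\sharp=Q_*+\nabla v^\sharp+\nabla^\perp z$. Insert cores by construction (c). This gives an admissible map $\psi^\sharp$, with the same $a$ and $A$, which equals $\psi$ outside the ball.

By (5.5), the change of $E$ equals the change of $\int e_*$ plus $2\int_{\omega_a}J_*\cdot\nabla(v^\sharp-v)$. The field $J_*$ is divergence free and tangent to $\partial\omega$. So this last integral equals minus the integral over the discs $O_i$, which is
$$
O\big((n\varepsilon^2)^{1/2}t\tau\big)=o(t^2\tau^2).
$$
Minimality thus gives $\int_{B_r}\tilde e\le\int_{B_r}\tilde e^\sharp+o(1)$.

We estimate $\tilde e^\sharp$ by Taylor's formula where $\chi=0$, by (5.5) in the shell where $\chi>0$, and by (5.4) in the discs. The radial derivative of $f^\sharp$ contributes $O(\varepsilon^2/t^2)$. Writing $S_\beta=B_{r_\infty}\setminus B_{(1-\beta)r_\infty}$, we obtain
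$$
\begin{aligned}\limsup\int_{B_r}\tilde e\le{}&\int_{B_{r_\infty}}q(\nabla v',\sigma')+C\int_{S_\beta}(|\nabla v'|^2+\sigma'^2)\\&+C\beta\big(1+\|v'\|_{H^1(\partial B_{r_\infty})}^2\big)+\frac C\beta\|v_\infty-v'\|_{L^2(\partial B_{r_\infty})}^2 .\end{aligned}
$$
Let $(v',\sigma')$ tend in $H^1\times L^2$ to the minimizer of $\int_{B_{r_\infty}}q$ with the boundary values of $v_\infty$, in such a way that the traces of $v'$ converge in $H^1$. Then let $\beta\to0$. We conclude that $\limsup\int_{B_r}\tilde e$ is at most the minimum of this problem.

*Step 4. Conclusion.* By (A.1) and Step 3, the pair $(v_\infty,\sigma_\infty)$ is itself the minimizer. Applying (A.1) to $B_{r'}\setminus\overline{B_\vartheta}$, with $r'\uparrow r_\infty$, we also get
$$
\limsup\int_{B_\vartheta}\tilde e\le\int_{B_\vartheta}q(\nabla v_\infty,\sigma_\infty).
$$
Minimizing in $\sigma$ shows that $\sigma_\infty$ is a linear function of $\nabla v_\infty$. Thus $v_\infty$ solves a uniformly elliptic equation with constant coefficients, with the natural boundary condition on the flat part in the boundary case.

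Since $\int_{B_{1/2}}q(\nabla v_\infty,\sigma_\infty)\le1$, we have $q(\nabla v_\infty,\sigma_\infty)\le C'$ on $B_{1/4}$, where $C'$ depends only on $c_0$. Therefore
$$
\mathcal X(x,\vartheta t)\le(\pi C'+o(1))\tau^2 .
$$
With $C_0=\pi C'+2$ this is a contradiction. ∎
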